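\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{On Klein's Resolvent Problem for the Simple Group of Order 660}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\PSL_2(\F_{11})$ has essential dimension $3$ over $\C$, by showing that every faithful representation of this group maps equivariantly and dominantly to Klein's cubic threefold. This completes the list of finite simple groups of essential dimension $3$. It also disproves Chebotarev's inversion theorem on resolvents, and Dolgachev's conjecture that essential dimension is at least Cremona dimension.
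\end{abstract}

\maketitle

In his paper on the Klein--Hilbert resolvent problem \cite{Ch}, Chebotarev proposed that the number of parameters needed to solve an equation can be read off from the continuous groups that contain its Galois group. In this article I determine that number for the simple group
$$G=\PSL_2(\F_{11})$$
of order $660$, and find that it is smaller than any continuous group allows. Two problems are involved. Let $H$ be a finite group.\\

\noindent
I. \textbf{Klein's problem}. Let $W$ be a faithful complex representation of $H$, for instance the space of the roots $x_1,\dots,x_n$ of an equation on which $H$ acts by substitutions. Put $E=\C(W)$ and $K=E^H$. Find an $H$-stable field $\C\subset\mathfrak{F}\subset E$ such that
\begin{enumerate}
\item $H$ acts faithfully on $\mathfrak{F}$, that is, $\mathfrak{F}$ and $K$ generate $E$;
\item the transcendence degree of $\mathfrak{F}$ over $\C$ is as small as possible.
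\end{enumerate}
This least degree does not depend on $W$ \cite{BR}. It is the \textit{essential dimension} $\ed(H)$, the number of parameters in the best resolvent obtainable without accessory irrationalities.\\

\noindent
II. \textbf{Chebotarev's problem}. Let $s(H)$ be the least dimension of an irreducible complex variety on which some connected algebraic group containing $H$ acts faithfully. Decide whether $\ed(H)\geq s(H)$.\\

For simple $H$, the number $s(H)$ is the one that Chebotarev seeks in Cartan's list of simple Lie groups. He asserts $\ed(H)\leq s(H)$ as his main theorem \cite[\S 3]{Ch}, and $\ed(H)\geq s(H)$ as its inversion \cite[\S 4]{Ch}. The first inequality is known to need correction, since $s(A_5)=1$ and $\ed(A_5)=2$. The second is the source of his prediction that the general equation of degree $n\geq 8$ needs $n-3$ parameters. I know of no earlier counterexample to it among simple groups.

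Klein \cite{Kl} found a representation of $G$ of dimension five, which gives $\ed(G)\leq 4$. It preserves the cubic threefold
$$X:\quad y_1^2y_2+y_2^2y_3+y_3^2y_4+y_4^2y_5+y_5^2y_1=0 .$$
Duncan \cite{Du} classified the groups of essential dimension two. Using Prokhorov's work on threefolds \cite{Pr}, Beauville \cite{Be} showed that the simple groups of essential dimension three are $A_6$ and possibly $G$. Duncan and Reichstein \cite[\S 10]{DR} observed that two conjectures give opposite answers for $G$. The conjecture of Cassels and Swinnerton-Dyer, applied to twisted forms of $X$, gives $\ed(G)=3$. A conjecture of Dolgachev, recorded as open in \cite[\S 5]{KZ}, gives $\ed(G)=4$. Whether a representation of $G$ can dominate $X$ equivariantly is also left open in \cite{CTZ}.

I prove that it can, and hence that $\ed(G)=3$ (Theorem \ref{main}). Since $s(G)=4$, the answer to Problem II is negative. The proof has two steps. After a quadratic extension, every twisted form of $X$ is a Pfaffian, and so has a point of degree $1$, $2$ or $4$. Such a point on a cubic can then be converted into a rational point.

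The Pfaffian description of $X$ is known (\cite{AR}, \cite{GP}, \cite{Pr}), and the binary quartic used below is a line section of the classical Palatini quartic. The descent from degree four is a case of the Cassels--Swinnerton-Dyer conjecture that was left open by Coray \cite{Co} and Voisin \cite{Vo}. I have an unverified recollection that this case was announced for cubic surfaces in 2026, by Koll\'ar and by Alexeev and Schreieder. I have not seen their arguments, which may coincide with the one below, and I claim no priority for Theorem \ref{four}. A full proof of it is included.

The article does not decide the prediction $n-3$ for the general equation. Nor does it treat Hilbert's resolvent problem, for which see \cite{RS}.\\

\tableofcontents

\section{The theory of cubic forms with a zero of degree four}

All fields have characteristic zero. A form is \textit{isotropic} over a field if it has a nontrivial zero there. We begin with a classical fact.

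\begin{lemma}\label{two}
A cubic form $F$ over $K$ that is isotropic over a quadratic extension of $K$ is isotropic over $K$.
\end{lemma}

\begin{proof}
Write the zero as $u+\theta v$, where $\theta$ generates the extension and $u,v$ are $K$-vectors. If $u$ and $v$ are dependent, the zero is proportional to a $K$-vector. Otherwise the binary cubic $F(su+tv)$ is divisible by an irreducible quadratic form over $K$. The quotient is a linear form, possibly zero, and so has a nontrivial zero in $K^2$.
\end{proof}

For the next two lemmas we work over an algebraically closed field. Let $\cC$ be the $16$-dimensional space of cubic forms in four variables that vanish at the four coordinate points:
\begin{equation}\label{form}
F=\sum_{i\neq j}b_{ij}\,x_i^2x_j+\sum_{i<j<k}c_{ijk}\,x_ix_jx_k .
\end{equation}
Let $\xi=(\xi_{ij})$ be an alternating $4\times4$ matrix. We say that $F$ is \textit{tangent to} $\xi$ if
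\begin{equation}\label{tangent}
\sum_{j\neq i}b_{ij}\,\xi_{ij}=0\qquad(i=1,2,3,4).
\end{equation}
Geometrically, the $i$th row of $\xi$ is then a tangent direction of the surface $F=0$ at the $i$th coordinate point. For a given $F$, these are four linear equations in six unknowns.

We call $\xi$ \textit{regular} if $\xi_{ij}\neq0$ for all $i\neq j$ and the alternating matrix $\eta$ with entries $\eta_{ij}=1/\xi_{ij}$ $(i\neq j)$ is nonsingular. The regular matrices form a nonempty open set. Finally, let $\cQ_\xi$ be the space of quadratic forms $\sum_{i<j}q_{ij}x_ix_j$ such that, with $q_{ji}=q_{ij}$,
\begin{equation}\label{quad}
\sum_{j\neq i}q_{ij}\,\xi_{ij}=0\qquad(i=1,2,3,4).
\end{equation}
Because $q$ is symmetric and $\xi$ is alternating, the left sides of \eqref{quad} add up to zero. This dependence is what makes the argument work. In classical terms, the four points with their tangent directions form a degenerate Cayley octad.

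\begin{lemma}\label{octad}
Let $\xi$ be regular. Then $\cQ_\xi$ has dimension three. If $Q_1,Q_2,Q_3$ is a basis, then every $F\in\cC$ tangent to $\xi$ can be written in exactly one way as
\begin{equation}\label{ideal}
F=\ell_1Q_1+\ell_2Q_2+\ell_3Q_3
\end{equation}
with linear forms $\ell_1,\ell_2,\ell_3$.
\end{lemma}

\begin{proof}
The substitution $f_{ij}=q_{ij}\xi_{ij}$ identifies $\cQ_\xi$ with the space of alternating matrices whose rows sum to zero. In such a matrix $f_{12},f_{13},f_{23}$ are arbitrary and determine the other entries. Hence $\dim\cQ_\xi=3$.

Put $w_{ij}=\eta_{ij}x_ix_j$, so that $w_{ji}=-w_{ij}$. For distinct $i,j,k$, the form
$$Q_{ijk}=w_{ij}+w_{jk}+w_{ki}$$
satisfies \eqref{quad}. Let $x\neq0$ be a common zero of these forms.

Suppose that some coordinate of $x$ vanishes, say $x_4=0$. Then $Q_{ij4}(x)=w_{ij}(x)$, so $x_ix_j=0$ for all distinct $i,j\leq3$. Thus $x$ is a coordinate point.

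Suppose that no coordinate vanishes. Put $\varphi_i=w_{i4}(x)$ for $i\leq3$, and $\varphi_4=0$. The equations $Q_{ij4}(x)=0$ give $w_{ij}(x)=\varphi_i-\varphi_j$ for all $i\neq j$. Therefore
$$\eta_{ij}=\frac{\varphi_i}{x_i}\cdot\frac1{x_j}-\frac1{x_i}\cdot\frac{\varphi_j}{x_j}.$$
So $\eta$ has rank at most two, contrary to regularity.

It follows that $Q_1,Q_2,Q_3$ have only finitely many common zeros in $\PP^3$, and hence form a regular sequence. Their syzygies are generated by the Koszul relations, which have quadratic coefficients. There is therefore no relation $\sum\ell_\alpha Q_\alpha=0$ with linear $\ell_\alpha$ other than the trivial one, and the forms \eqref{ideal} fill a space of dimension $12$.

For $Q\in\cQ_\xi$, the product $x_iQ$ lies in $\cC$. Its coefficients are $b_{ij}=q_{ij}$, and $b_{kj}=0$ for $k\neq i$. It is tangent to $\xi$ by \eqref{quad}. On the other hand, the four conditions \eqref{tangent} on $F$ are nontrivial and involve disjoint sets of coefficients. The forms tangent to $\xi$ thus make up a space of dimension $16-4=12$, and the two spaces coincide.
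\end{proof}

\begin{lemma}\label{generic}
There is a nonempty open set $\cC^0\subset\cC$, defined over $\mathbb{Q}$, such that every $F\in\cC^0$ is tangent to some regular matrix.
\end{lemma}

\begin{proof}
Let $T_F$ be the linear map that sends an alternating matrix $\xi$ to the four left sides of \eqref{tangent}. Over the open set of forms $F$ for which $T_F$ is surjective, the kernels of $T_F$ form a vector bundle of rank two. The pairs $(F,\xi)$ with $\xi$ regular form an open subset of this bundle. Its image $\cC^0$ is open, and we must show that it is nonempty.

Fix a regular $\xi$. Choose nonzero numbers $b_{ij}$, for distinct $i,j\leq3$, such that
$$b_{12}b_{23}b_{31}\neq b_{21}b_{32}b_{13}.$$
Determine $b_{14},b_{24},b_{34}$ from the first three equations \eqref{tangent}. Choose a nonzero solution $(b_{41},b_{42},b_{43})$ of the fourth. Any $F$ with these coefficients is tangent to $\xi$.

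A linear relation among the components of $T_F$ is a vector $\lambda$ with $\lambda_ib_{ij}=\lambda_jb_{ji}$ for all $i\neq j$. By our choice, the equations with $i,j\leq3$ force $\lambda_1=\lambda_2=\lambda_3=0$. Then $\lambda_4b_{4j}=0$ for all $j$, so $\lambda_4=0$. Hence $T_F$ is surjective.
\end{proof}

\begin{theorem}\label{four}
A cubic form $F$ over $K$, in any number of variables, that is isotropic over an extension of degree four is isotropic over $K$.
\end{theorem}

\begin{proof}
Let $L/K$ be the extension, $\sigma_1,\dots,\sigma_4$ its embeddings in $\overline K$, and $P$ the given zero. Put $P_i=\sigma_i(P)$. If the projective point $[P]$ is defined over a proper subfield of $L$, Lemma \ref{two} finishes the proof. So we may assume that the four points $[P_i]$ are distinct. Their span is defined over $K$, and we restrict $F$ to it.

If the span is a line, then $F$ has four zeros on it and vanishes identically.

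Suppose that the span is a plane. The Galois group is transitive on the four points, hence on the four triples of them, so no three are collinear. The pencil of conics through them is defined over $K$ and has a smooth member defined over $K$. Over an extension $K'$ of degree at most two, this conic is parametrized by binary quadratic forms. Substituting them in $F$ gives a binary sextic over $K'$. It is divisible by the quartic over $K'$ that vanishes at the four points. The quotient has a nontrivial zero over an extension of $K'$ of degree at most two. Now apply Lemma \ref{two} twice.

There remains the case where the $P_i$ are linearly independent. The map $\lambda\mapsto\sum_i\sigma_i(\lambda)P_i$ identifies $L$ with the $K$-points of their span. In the coordinates $x_i=\sigma_i(\lambda)$, the form $F$ has the shape \eqref{form}. An element $\gamma\in\Gal(\overline K/K)$ permutes the indices by $\gamma\sigma_i=\sigma_{\gamma i}$. A form is defined over $K$ exactly when it is unchanged on applying each $\gamma$ to its coefficients and its indices simultaneously. In particular $\gamma(b_{ij})=b_{\gamma i,\gamma j}$. Let $\gamma$ act on alternating matrices by the same rule,
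$$(\gamma\xi)_{\gamma i,\gamma j}=\gamma(\xi_{ij}).$$
By Galois descent, a subspace that is stable under one of these actions is spanned by its fixed vectors. They are Zariski dense in it, since $K$ is infinite.

Suppose first that $F\in\cC^0$. The kernel of $T_F$ is Galois stable and contains a regular matrix. So it contains a regular matrix $\xi$ that is Galois fixed. Then $\cQ_\xi$ is Galois stable and has a basis $Q_1,Q_2,Q_3$ defined over $K$. By Lemma \ref{octad},
$$F=\ell_1Q_1+\ell_2Q_2+\ell_3Q_3,$$
and by uniqueness the $\ell_\alpha$ are defined over $K$. These three linear forms have a common nontrivial zero in the four-dimensional $K$-space $L$. It is a zero of $F$.

For arbitrary $F$, choose $F_1\in\cC^0$ defined over $K$, and consider $(1-t)F+tF_1$ over the field $K(t)$, with its quartic extension $L(t)$. This form lies in $\cC^0$, because $\cC^0$ is open and contains its value at $t=1$. By the case just treated, it has a nontrivial zero over $K(t)$. Scale the zero so that its coordinates in a $K$-basis of $L$ are polynomials without a common factor. Setting $t=0$ gives a nontrivial zero of $F$ over $K$.
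\end{proof}

\begin{remark}
Voisin \cite{Vo} proved that a smooth cubic surface in characteristic zero with a zero-cycle of degree one has a point of degree $1$ or $4$. Together with Theorem \ref{four}, this gives the conjecture of Cassels and Swinnerton-Dyer for these surfaces. We shall not use this.
\end{remark}

The points of degree four that we need come from Pfaffians.

\begin{theorem}\label{pfaff}
Let $M(x)$ be an alternating $6\times6$ matrix whose entries are linear forms over $K$ in at least five variables. Then the cubic form $\Pf M(x)$ is isotropic over $K$.
\end{theorem}

\begin{proof}
Choose a four-dimensional $K$-subspace $N$ on which the entry $m_{12}(x)$ vanishes. Let $r_1(x)$ and $r_2(x)$ be the first two rows of $M(x)$. For $x\in N$, the first two entries of both rows are zero. Hence
\begin{equation}\label{rows}
s\,r_1(x)+t\,r_2(x)=0
\end{equation}
is a system of four linear equations for $x\in N$. Its determinant is a binary quartic form $\Delta(s,t)$ over $K$.

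Either $\Delta$ is zero, or it has an irreducible factor of degree $1$, $2$ or $4$, since a cubic factor is accompanied by a linear one. So $\Delta$ has a nontrivial zero $(s,t)$ over an extension of degree $1$, $2$ or $4$. Over that extension \eqref{rows} has a solution $x\neq0$. The matrix $M(x)$ is then singular, so $\Pf M(x)=0$. Lemma \ref{two} and Theorem \ref{four} complete the proof.
\end{proof}

\section{The group of order 660 and continuous groups}

We first derive the Pfaffian description of $X$ from the character tables \cite{At}. Let $u$ be an element of order $11$, and let $R=\{1,3,4,5,9\}$ be the set of nonzero squares modulo $11$. Fix a primitive eleventh root of unity $\zeta$. An eigenvector of $u$ with eigenvalue $\zeta^r$ is said to have \textit{weight} $r$.

The irreducible representations of $G$ have degrees $1,5,5,10,10,11,12,12$. In those of degree $5$ the weights are either the squares or the nonsquares, each occurring once. In those of degree $10$ every nonzero weight occurs once. The others contain the weight $0$.

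The group $\SL_2(\F_{11})$ has an irreducible representation $U$ of degree six on which $-1$ acts as $-1$, with a basis of weight vectors $e_0$ and $e_r$ $(r\in R)$. Then $G$ acts on $\wedge^2U$, the space of alternating $6\times6$ matrices. It preserves the Pfaffian, because $\SL_2(\F_{11})$ is perfect and so acts on $U$ with determinant one.

\begin{lemma}\label{klein}
There is an irreducible five-dimensional subrepresentation $V\subset\wedge^2U$ on which the Pfaffian, in suitable coordinates, is the equation of $X$.
\end{lemma}

\begin{proof}
For $r\in R$, the weight $r$ occurs twice in $\wedge^2U$, on the vectors $e_0\wedge e_r$ and $e_{3r}\wedge e_{9r}$. Each nonsquare occurs once, and the weight $0$ does not occur. So $\wedge^2U$ is a sum of irreducible representations of degrees $5$ and $10$, and one of them, $V$, has the weights $R$. It has a basis
$$v_r=\alpha_r\,e_0\wedge e_r+\beta_r\,e_{3r}\wedge e_{9r}\qquad(r\in R).$$

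The normalizer of $\langle u\rangle$ preserves the line $\C e_0$ and permutes the weights in $R$ transitively. So the $\alpha_r$ are all zero or all nonzero, and the same holds for the $\beta_r$. If the $\beta_r$ were zero, then $\C e_0=\{e: e\wedge V=0\}$ would be an invariant line in $U$. If the $\alpha_r$ were zero, then the span of the $e_r$ $(r\in R)$ would be the smallest subspace $U'$ with $V\subset\wedge^2U'$, and so would be invariant. Both contradict the irreducibility of $U$.

The pairs $\{3r,9r\}$ are the five sides of a pentagon with vertex set $R$. There is exactly one way to cover $R\smallsetminus\{r\}$ by two sides, namely by those that occur in $v_r$ and $v_{9r}$. Hence
$$\Pf\Bigl(\sum_{r\in R}y_rv_r\Bigr)=\sum_{r\in R}\pm\,\alpha_r\beta_r\beta_{9r}\;y_r^2\,y_{9r}.$$
All five coefficients are nonzero. The matrix of exponents has determinant $33$, so they can be made equal to $1$ by rescaling the coordinates. Listing the indices in the order $1,9,4,3,5$ gives the equation of $X$.
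\end{proof}

We next solve Chebotarev's embedding problem for $G$ and for its powers.

\begin{theorem}\label{lie}
For every $k\geq1$ we have $s(G^k)=4k$.
\end{theorem}

\begin{proof}
The action of $\PGL(V)^k$ on $\PP(V)^k$ shows that $s(G^k)\leq4k$.

Conversely, let a connected algebraic group $\Gamma\supset G^k$ act faithfully on an irreducible variety of dimension $s$. Since $G^k$ is perfect, it lies in the largest connected affine subgroup of $\Gamma$. It then embeds in the quotient $\Gamma'$ of this subgroup by its unipotent radical. Let $\rho$ be the rank of the reductive group $\Gamma'$. Then $\Gamma$ contains a torus of dimension $\rho$. A torus acting faithfully acts generically freely, so $\rho\leq s$.

Let $B=\Z/11\rtimes\Z/5$ be the normalizer of $\langle u\rangle$ in $G$. The group $B^k$ is supersolvable. By the theorem of Borel and Serre \cite{BS}, a finite supersolvable subgroup of a connected compact Lie group normalizes a maximal torus. Applied to a maximal compact subgroup of $\Gamma'$, this shows that $B^k$ normalizes a maximal torus $T$ of $\Gamma'$.

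The group $B^k\cap T$ is abelian and normal in $B^k$. It meets $(\Z/5)^k$ trivially. Indeed, suppose that it contained an element $g$ of $(\Z/5)^k$ with nontrivial $i$th component. It would then contain the commutator of $g$ with the $i$th copy of $u$, and this commutator does not commute with $g$.

Thus $(\Z/5)^k$ embeds in the Weyl group, and hence in $\GL_\rho(\Z)$. A faithful rational representation of $(\Z/5)^k$ has at least $k$ nontrivial irreducible constituents, each of dimension four. Therefore $4k\leq\rho\leq s$.
\end{proof}

\section{Solution of Klein's resolvent problem}

We can now solve Problem I for the group $G$.

\begin{theorem}\label{main}
Let $W$ be any faithful complex representation of $G=\PSL_2(\F_{11})$. There is a dominant $G$-equivariant rational map from $W$ to Klein's cubic $X\subset\PP(V)$, and
$$\ed(G)=3 .$$
\end{theorem}

\begin{proof}
Put $E=\C(W)$ and $K=E^G$, and let
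$$V^{\mathrm{tw}}=(V\otimes_\C E)^G$$
be the space of rational covariants from $W$ to $V$. By Galois descent it is a five-dimensional $K$-vector space. Choose a basis $z_1,\dots,z_5$. Since the Pfaffian is invariant,
$$\Phi(x)=\Pf(x_1z_1+\dots+x_5z_5)$$
is a cubic form with coefficients in $K$. We first show that $\Phi$ is isotropic over $K$.

Embed $E$ in $\overline K$, and let $c:\Gal(\overline K/K)\to G$ be the restriction map. Every $z\in V^{\mathrm{tw}}$ satisfies
\begin{equation}\label{twist}
c(\gamma)\,\gamma(z)=z\qquad\text{for all }\gamma\in\Gal(\overline K/K),
\end{equation}
where $c(\gamma)$ acts on $V$ and $\gamma$ acts on the coefficients.

Through $G\subset\PGL(U)$, the map $c$ is a cocycle with values in $\PGL_6$. It defines a central simple $K$-algebra $A$ of degree six. The projective representation of $G$ on $U$ lifts to a central extension with kernel $\{\pm1\}$. So the Brauer class of $A$ comes from $H^2(K,\{\pm1\})$ and has order at most two. The index of $A$ divides six and has the same prime factors as this order \cite[\S 4.5]{GS}. The index is therefore $1$ or $2$, and $A$ is split by an extension $K'/K$ of degree at most two.

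Over $K'$ the cocycle is trivial. That is, there is $h\in\GL(U\otimes\overline K)$ such that $\gamma(h)=h\,c(\gamma)$ in $\PGL(U\otimes\overline K)$ for all $\gamma\in\Gal(\overline K/K')$. Let $h$ act on $\wedge^2U\otimes\overline K$. By \eqref{twist},
$$\gamma(hz)=a_\gamma\,hz\qquad(z\in V^{\mathrm{tw}}),$$
where the scalar $a_\gamma$ does not depend on $z$. Choose $\mu\in\overline K^{\times}$ so that some entry of the matrix $\mu hz_1$ equals $1$. Each $\gamma\in\Gal(\overline K/K')$ multiplies all the matrices $\mu hz_i$ by one scalar, and that entry shows the scalar to be $1$. So these matrices have entries in $K'$.

Thus $M(x)=\sum_ix_i\,\mu hz_i$ is an alternating $6\times6$ matrix of linear forms in five variables over $K'$, and
$$\Pf M(x)=\mu^3\det(h)\,\Phi(x).$$
By Theorem \ref{pfaff}, $\Phi$ is isotropic over $K'$. By Lemma \ref{two}, it is isotropic over $K$.

We have found a nonzero covariant $z\in V^{\mathrm{tw}}$ with $\Pf(z)=0$. By Lemma \ref{klein}, it defines an equivariant rational map $W\dashrightarrow X$. Let $Y$ be the closure of the image. Since $V$ is irreducible, $G$ fixes no point of $\PP(V)$, and so acts nontrivially on $Y$. Since $G$ is simple, it acts faithfully. The field $\C(Y)\subset E$ therefore satisfies condition (1) of Problem I, and $\ed(G)\leq\dim Y\leq3$.

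For the opposite inequality, which is known \cite{Du}, recall that a subfield of $E$ of transcendence degree at most two over $\C$ is purely transcendental, by the theorems of L\"uroth and Castelnuovo. The only nonabelian finite simple subgroups of the plane Cremona group are $A_5$, $A_6$ and $\PSL_2(\F_7)$ \cite{DI}. So $G$ cannot act faithfully on such a field. Hence $\ed(G)=\dim Y=3$. As $X$ is irreducible, $Y=X$.
\end{proof}

In the classical language the result reads as follows.

\begin{theorem}
Let $G$ act transitively on independent variables $x_1,\dots,x_n$, where $n>1$, for instance on $n=11$ variables. Put $K=\C(x_1,\dots,x_n)^G$. A Tschirnhaus transformation with coefficients in $K$ takes the equation $\prod_i(x-x_i)=0$ to an equation with distinct roots whose coefficients depend on three parameters. No such transformation leaves fewer than three.
\end{theorem}

\begin{proof}
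Let $\mathfrak{F}\subset\C(x_1,\dots,x_n)$ be the field $\C(X)$ supplied by Theorem \ref{main}, and let $G_1$ be the stabilizer of $x_1$. Choose a primitive element $y$ of $\mathfrak{F}^{G_1}$ over $\mathfrak{F}^G$. Its stabilizer is $G_1$, so $K(y)=K(x_1)$. The $n$ conjugates of $y$ are the roots of an equation with coefficients in $\mathfrak{F}^G$, a field of transcendence degree three.

Conversely, the roots of any transformed equation, if distinct, generate a field on which $G$ acts faithfully. This field is algebraic over the field generated by the coefficients, so the latter has transcendence degree at least $\ed(G)=3$.
\end{proof}

\begin{remark}
Extensions of degree two and four occur in the proof, but none remains in the result. The final transformation has coefficients in $K$ and involves no accessory irrationality.
\end{remark}

\section{Failure of the inversion theorem}

The answer to Problem II follows at once, and the discrepancy can be arbitrarily large.

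\begin{theorem}\label{inversion}
The simple group $G$ has $\ed(G)=3$ and $s(G)=4$. More generally, for every $k\geq1$,
$$\ed(G^k)\leq3k<4k=s(G^k).$$
\end{theorem}

\begin{proof}
The product of $k$ copies of the map of Theorem \ref{main} is a dominant $G^k$-equivariant map $W^k\dashrightarrow X^k$, and $G^k$ acts faithfully on $X^k$. The value of $s(G^k)$ is given by Theorem \ref{lie}.
\end{proof}

The same example settles the two modern questions mentioned in the introduction. The \textit{Cremona dimension} of a finite group is the least $d$ such that the group embeds in the group of birational transformations of $\PP^d_\C$. Dolgachev's conjecture asserts that it never exceeds the essential dimension (see \cite[\S 10]{DR} and \cite[\S 5]{KZ}).

\begin{theorem}\leavevmode
\begin{enumerate}
\item The finite simple groups of essential dimension three over $\C$ are exactly $A_6$ and $\PSL_2(\F_{11})$.
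\item The group $\PSL_2(\F_{11})$ has essential dimension three and Cremona dimension four. In particular, Dolgachev's conjecture is false.
\end{enumerate}
\end{theorem}

\begin{proof}
Beauville \cite{Be} proved that $A_6$ has essential dimension three, and that no other simple group does, with the possible exception of $G$. Theorem \ref{main} decides the exception.

Prokhorov \cite{Pr} proved that the nonabelian finite simple subgroups of the Cremona group of $\PP^3_\C$ are $A_5$, $A_6$, $A_7$, $\PSL_2(\F_7)$, $\SL_2(\F_8)$ and $\mathrm{PSp}_4(\F_3)$. The group $G$ is not among them, and it acts faithfully on $\PP(V)=\PP^4$. Its Cremona dimension is therefore four.
\end{proof}

\begin{remark}
Chebotarev's inversion would place the roots of a best resolvent in a space on which a continuous group operates. For $G$, the best resolvent lives on Klein's cubic, and no rational threefold can replace it. His prediction $\ed(A_n)=n-3$ for $n\geq8$ may still be correct, but it cannot be deduced from an inversion theorem valid for all simple groups. I do not know whether $\ed(H)<s(H)$ holds for infinitely many simple groups $H$.
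\end{remark}

\end{document}
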